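\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Index obstructions to immersions with small curvature\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

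\begin{abstract}
We prove Gromov's codimension $k$ conjecture: a closed enlargeable $n$-manifold
immersed in the unit ball of $\R^{n+k}$ has normal curvature at least
$2j/(\pi k)-1$, where $j^2$ is the first Dirichlet eigenvalue of the ball. There
is no restriction on $n$ or $k$, and no spin assumption.

The proof rests on a vanishing theorem for Callias operators in which the
curvature of the coefficient bundle has to be controlled only along $k$-planes.
To obtain it, we show that a Callias potential can be made arbitrarily steep, at
almost no cost, by adding a stable solution of an Allen--Cahn equation.
\end{abstract}

\section{Introduction}

A basic question of extrinsic geometry is how much a closed manifold has to bend
in order to fit into the Euclidean unit ball. For a smooth immersion
$f\colon X^n\to\R^{n+k}$ the bending is measured by the \emph{normal curvature}
$\kappa(f)=\max_{|\tau|=1}|\II(\tau,\tau)|$. In large codimension topology
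matters little. Gromov \cite{GrK} immersed the $n$-torus in a unit ball with
$\kappa=\sqrt{3n/(n+2)}$, and Petrunin \cite{Pe} showed that this is optimal.

In small codimension, lower bounds come from obstructions to positive scalar
curvature, such as enlargeability. We call a closed connected Riemannian
$n$-manifold \emph{enlargeable} if for each $\delta>0$ some oriented covering has
a smooth $\delta$-Lipschitz map to $S^n$ which is constant outside a compact set
and has non-zero degree. We do not require the coverings to be spin. Examples are
tori, manifolds of non-positive sectional curvature, and their connected sums
with arbitrary closed manifolds.

Gromov and Lawson \cite{GL} discovered that an enlargeable submanifold of
codimension two can obstruct positive scalar curvature on the ambient manifold.
Hanke, Pape and Schick \cite{HPS} explained this by an index argument. They
extend a flat bundle from the normal circle bundle over the complement of the
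submanifold, and pass to a double. Then they confront the index of the
submanifold with a vanishing theorem that ignores the curvature created by
doubling.

Gromov \cite{GrM,GrK} turned the obstructions of codimension one and two into
lower bounds for $\kappa$ which are linear in $n$. Dirac operator proofs of the
underlying width estimates are due to Zeidler \cite{Ze} and Cecchini \cite{Ce}.
The expected bound for general $k$ is stated in \cite{GrK} as the
\emph{Codimension $k$ Conjecture}. We prove it by an index argument which, like that of
\cite{HPS}, involves a double and a vanishing theorem.

\begin{theorem}\label{thm:main}
Let $f$ be a smooth immersion of a closed enlargeable $n$-manifold in the closed
unit ball of $\R^N$, where $N=n+k$ and $k\ge1$. Let $j$ be the first positive
zero of the Bessel function $J_{N/2-1}$. Then
\[
 \kappa(f)\ \ge\ \frac{2j}{\pi k}-1\ \ge\ \frac{n+k}{\pi k}-1 .
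\]
\end{theorem}

This is a consequence of an eigenvalue estimate in which $n$ does not appear. Put
\[
 \Lambda_1=\frac{\pi^2}{4},\qquad
 \Lambda_k=\frac{49}{20}\,k^2<\frac{\pi^2}{4}\,k^2\quad\text{for }k\ge2 .
\]

\begin{theorem}\label{thm:eigen}
Let $f\colon X^n\to\R^{n+k}$ be a smooth immersion of a closed enlargeable
manifold with $\kappa(f)\le1$. Then the first Dirichlet eigenvalue of the open
$1$-neighborhood of $f(X)$ is at most $\Lambda_k$.
\end{theorem}

\begin{remark}
Much of the earlier work concerns immersions in the unit sphere $S^N$. There the
Gauss equation gives a bound of order $\sqrt{n/k}$. Using minimal hypersurfaces,
Gromov \cite{GrF} describes bounds of about $N/(16\pi)$ for $k=3$ and
$N/(400\pi)$ for $k=4$. For general $k$ he outlines a route to a bound $c_kN$
with extremely small $c_k$. Viewing $S^N$ as the boundary of a ball, we get
$\kappa\ge\frac{N+1}{\pi(k+1)}-2$ from Theorem \ref{thm:main}.

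The recent width theorem of \cite{OA} and the descent through singular
hypersurfaces of \cite{BZ} are natural tools for bounds of the form $c_kN$. We
use neither. To our knowledge the conjecture was open for every $k\ge3$, even
for tori.
\end{remark}

For $k\ge3$ the normal spheres are simply connected, so no flat bundle detects
them. We twist instead with the exterior algebra of the normal bundle. Its
curvature enters the Schr\"odinger--Lichnerowicz formula through a term which can
grow with $n$, and this is the main difficulty. We overcome it by modifying the
potentials provided by enlargeability. For a continuous function $V$ on a closed
manifold we write $-\Delta\ge V$ if $\int|d\phi|^2\ge\int V\phi^2$ for all
$\phi\in H^1$.

\begin{theorem}\label{thm:steep}
Let $0<\eps\le1$, $K>0$ and $M=\max\{4,2K/\eps\}$. Let $Y$ be a closed Riemannian
manifold, $V$ a continuous function with $-\Delta\ge V$, and $a\in C^\infty(Y)$.
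Then there is $u\in C^\infty(Y)$ with $|u|\le M$ and
\[
 -\Delta\ \ge\ V+a^2-(a+u)^2+\max\{|du|,K\}-\eps(1+a^2).
\]
\end{theorem}

A spinor of low energy does not feel the twisting curvature in directions in
which a potential is steep. With $n$ potentials only $k$ directions remain. This
leads to the following result, whose terms are defined in Section
\ref{sec:data}. The operator $\cQ_\Pi$ collects the twisting curvature and the
derivative of $\eta$ along $\Pi$.

\begin{theorem}[Partial vanishing theorem]\label{thm:vanish}
Let $(Z,\nu,s)$, $s=(a,\eta)$, be a Callias datum of codimension $k$. Assume that
$-\Delta w+\frac14\scal\cdot w\ge\lambda w$ for some $\lambda\in\R$ and some
smooth positive function $w$ on $Z$. If
\begin{equation}\label{eq:hyp}
 \lambda+|s|^2-\sum_{j=1}^n|da_j|+\cQ_\Pi>0
\end{equation}
for every tangent $k$-plane $\Pi$ of $Z$, then $\deg s=0$.
\end{theorem}

\begin{remark}
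Gromov \cite{GrS} already reduced the dimension seen by a twisting curvature. In
dimensions at most $8$ he first performs a Schoen--Yau descent \cite{SY} and then
applies the Dirac operator on the resulting slice. Theorem \ref{thm:steep} is a
substitute for this descent which needs no regularity theory for minimal
hypersurfaces. The analogy between stable Allen--Cahn solutions and stable
hypersurfaces is well known \cite{SZ,To}. Dirac operators with several
anticommuting potentials were used by Wang, Xie and Yu \cite{WXY} for the cube
inequality.
\end{remark}

\section{Steep potentials and the Allen--Cahn equation}

In this section we prove Theorem \ref{thm:steep}. Let $m$ be a smooth positive
measure on $Y$, and let $\Delta_m$ be the associated weighted Laplacian. For
smooth $p>0$, integration by parts gives
\begin{equation}\label{eq:gs}
 \int|d\phi|^2\,dm=\int\frac{-\Delta_mp}{p}\,\phi^2\,dm
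 +\int p^2\,|d(\phi/p)|^2\,dm .
\end{equation}
In particular $-\Delta_m\ge-\Delta_mp/p$ as quadratic forms on $L^2(m)$.

\begin{proof}[Proof of Theorem \ref{thm:steep}]
We may assume that $Y$ is connected. Choose a smooth $V'$ with
$V-\eps/2\le V'\le V$, and let $w>0$ be a first eigenfunction of $-\Delta-V'$.
Then $-\Delta w/w\ge V-\eps/2$. Put $dm=w^2\,d\mathrm{vol}$. By \eqref{eq:gs},
applied to $w$ and the Riemannian measure, it suffices to find $u$ with
\begin{equation}\label{eq:goal}
 -\Delta_m+q\ \ge\ \max\{|du|,K\}-\eps\big(\tfrac12+a^2\big),
 \qquad q:=u^2+2au .
\end{equation}

Let $\omega(t)=\frac12(M^2-t^2)$ for $|t|\le M$ and $\omega(t)=0$ otherwise. Let
$G$ be a primitive of $\omega$. By the direct method, the functional
\[
 \mathcal E(u)=\int\Big(\tfrac12|du|^2+\tfrac12\omega(u)^2-2a\,G(u)\Big)dm
\]
has a minimizer $u$ among the $H^1$-functions with values in $[-M,M]$. Truncation
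at $\pm M$ does not increase $\mathcal E$, so $u$ minimizes in all of $H^1$.
Writing $\omega$ for $\omega(u)$, we get
\begin{equation}\label{eq:AC}
 \Delta_mu=-(u+2a)\,\omega .
\end{equation}
Hence $u$ is smooth. By the strong maximum principle for $M\mp u$, either
$\omega>0$ everywhere or $u\equiv\pm M$. The second variation of $\mathcal E$
gives
\begin{equation}\label{eq:stab}
 -\Delta_m+q\ \ge\ \omega .
\end{equation}
If $u\equiv\pm M$, this follows from the one-sided variations $u\mp t|\phi|$ with
$t\ge0$.

Equation \eqref{eq:AC} implies $\Delta_m\omega=-|du|^2+q\omega$. If $\omega>0$,
then \eqref{eq:gs} gives $-\Delta_m+q\ge|du|^2/\omega$. Averaging this with
\eqref{eq:stab}, we obtain
\begin{equation}\label{eq:A}
 -\Delta_m+q\ \ge\ |du| .
\end{equation}
If $u\equiv\pm M$, then \eqref{eq:A} is the same as \eqref{eq:stab}.

Next apply \eqref{eq:gs} to $p=\omega+1$. Since $p\ge1$ and
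$q\ge\frac12u^2-2a^2$,
\[
 -\Delta_m+q\ \ge\ \frac{|du|^2+q}{p}\ \ge\ \frac{|du|^2+u^2/2}{p}-2a^2 .
\]
We average with \eqref{eq:stab} again and find
\[
 -\Delta_m+q\ \ge\ U-\tfrac12-a^2,\qquad
 U:=\frac12\Big(p+\frac{|du|^2+u^2/2}{p}\Big).
\]
We have $U\ge(|du|^2+u^2/2)^{1/2}$ and $U\ge(M^2-u^2)/4$. Use the first bound
where $u^2\ge M^2/2$ and the second elsewhere. As $M\ge4$, this gives
$U\ge M/2$. Therefore
\begin{equation}\label{eq:B}
 -\Delta_m+q\ \ge\ \max\{|du|,M/2\}-\tfrac12-a^2 .
\end{equation}
Adding $1-\eps$ times \eqref{eq:A} to $\eps$ times \eqref{eq:B} yields
\eqref{eq:goal}.
\end{proof}

\section{Callias operators, doubling, and partial vanishing}

We now set up the index problem and prove Theorem \ref{thm:vanish}. Our reference
for Dirac operators and the index theorem is \cite{LM}.

\subsection{The index}\label{sec:data}

Let $Z$ be a Riemannian spin manifold without boundary, possibly incomplete, of
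even dimension $N=n+k$. Let $\nu\to Z$ be an oriented Euclidean bundle of rank
$k$ with a metric connection. Put $F=\R^n\oplus\nu$, with the trivial connection
on the first summand, and $E=\Lambda^*F\otimes\mathbb C$. For $\xi,\xi'\in F$
define
\[
 \gamma_E(\xi,\xi')=(\xi\wedge{}+\iota_\xi)+i(\xi'\wedge{}-\iota_{\xi'}).
\]
This operator is self-adjoint, and its square is $|\xi|^2+|\xi'|^2$. We identify
$F$ with $F\oplus0$. We grade $E=E^+\oplus E^-$ by
$i^{N/2}\gamma_E(\xi_1)\cdots\gamma_E(\xi_N)$, where $(\xi_i)$ is an oriented
orthonormal basis of $F$.

Let $S$ be the spinor bundle of $Z$, with grading $\epsilon_S$ and Clifford
multiplication $c$, where $c(e)^2=-|e|^2$. On $S\otimes E$ put
$\gamma=\epsilon_S\otimes\gamma_E$. Then $c$ and $\gamma$ anticommute, and all
products $c(e)\gamma(\xi,\xi')$ are self-adjoint. We write
$\gamma_1,\dots,\gamma_n$ for the values of $\gamma$ on the standard basis of
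$\R^n\subset F$.

Let $s=(a_1,\dots,a_n,\eta)$ be a smooth section of $F$. For a subspace
$\Pi\subset T_xZ$ with orthonormal basis $(e_i)$ define
\[
 \cR_\Pi=\sum_{i<j}c(e_i)c(e_j)R^E(e_i,e_j),\qquad
 \cQ_\Pi=\cR_\Pi+\sum_ic(e_i)\gamma(\nabla_{e_i}\eta).
\]
For $\Pi=T_xZ$ we omit the subscript. The last sum has norm at most the trace
norm $|\nabla\eta|_1$, by the singular value decomposition.

Let $\xi\wedge\xi'$ also denote the endomorphism
$\ip{\xi',\cdot}\xi-\ip{\xi,\cdot}\xi'$ of $F$. It acts on $E$ as the derivation
\begin{equation}\label{eq:der}
 \xi\wedge\iota_{\xi'}-\xi'\wedge\iota_\xi
 =\tfrac14[\gamma(\xi,0),\gamma(\xi',0)]+\tfrac14[\gamma(0,\xi),\gamma(0,\xi')].
\end{equation}
In particular $R^E$ is quadratic in $\gamma(\nu\oplus\nu)$.

\begin{definition}
We call $(Z,\nu,s)$ a \emph{Callias datum of codimension $k$} if $s$ is
transverse to the zero section, $|s|$ is proper, and for some $0<\theta<1$
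\begin{equation}\label{eq:growth}
 \sum_j|da_j|+|\nabla\eta|_1+\|\cR\|\le(1-\theta)|s|^2
\end{equation}
outside a compact set. The signed number of zeros of $s$ is denoted by $\deg s$.
\end{definition}

Let $Z_0\subset Z$ be a compact smooth domain which contains the zeros of $s$ in
its interior. Its double $Y$ is a closed spin manifold. Away from the zeros,
$\gamma_E(s/|s|)$ identifies $E^-$ with $E^+$. We use this identification to
extend $E$ over the second half of $Y$ by two copies of the mirror image of
$E^+$. Then $\gamma_E(s/|s|)$ extends, by interchanging the two copies, to an odd
self-adjoint involution $\widehat\gamma$ of $E$ on $Y\setminus s^{-1}(0)$. We
extend the Riemannian metric and the metric connections on $E^\pm$ from $Z_0$ to
$Y$ arbitrarily. Let $D$ be the Dirac operator on $S\otimes E\to Y$, graded by the
product of the gradings.

\begin{lemma}\label{lem:index}
The graded index of $D$ equals $\pm2^{N/2}\deg s$.
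\end{lemma}

\begin{proof}
Since $\widehat\gamma$ is invertible, $[E^+]-[E^-]$ is a sum of $K$-theory classes
supported in small balls around the zeros of $s$. As a graded module over the
Clifford algebra of $F_x$, the fiber $E_x$ is a sum of $2^{N/2}$ copies of the
spinor module. So each of these classes is $\pm2^{N/2}$ times the Bott generator,
according to the sign of the zero. Its Chern character has top degree, and the
Atiyah--Singer theorem gives the claim.
\end{proof}

\subsection{The vanishing theorem}

The passage from $T_xZ$ to $k$-planes takes place in the following lemma.

\begin{lemma}\label{lem:compress}
Let $Z_1\subset Z$ be compact. Let $\rho$ be a continuous function on $Z_1$ with
$\rho(x)+\cQ_\Pi>0$ for all $x\in Z_1$ and all $k$-planes $\Pi\subset T_xZ$. Then
there is $K>0$ such that
\[
 \rho(x)+\cQ+\sum_{j=1}^n\big(\mu_j+c(v_j)\gamma_j\big)>0
\]
whenever $x\in Z_1$, $v_j\in T_xZ$ and $\mu_j\ge\max\{|v_j|,K\}$.
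\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $K\to\infty$, each with a
unit spinor on which the quadratic form is non-positive. Each operator
$\mu_j+c(v_j)\gamma_j$ is non-negative, and $\rho+\cQ$ is bounded. Pass to a
subsequence along which the points, the spinors and the vectors $v_j/\mu_j$
converge, say to $x$, $\psi$ and $n_j$. Then $|n_j|\le1$ and
\[
 \ip{(\rho(x)+\cQ)\psi,\psi}\le0,\qquad I_j\psi=-\psi
 \quad\text{for }I_j:=c(n_j)\gamma_j .
\]
We have $I_j^2=|n_j|^2$, and $[I_i,I_j]=2\ip{n_i,n_j}\gamma_i\gamma_j$ for
$i\ne j$. Hence $n_1,\dots,n_n$ are orthonormal.

Let $\Pi$ be their orthogonal complement. Expand $\cQ$ in an orthonormal basis
which contains the $n_j$. A term containing $c(n_j)$ anticommutes with $I_j$, so
its expectation in $\psi$ vanishes. Thus
$\ip{\cQ\psi,\psi}=\ip{\cQ_\Pi\psi,\psi}$, which contradicts the assumption.
\end{proof}

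\begin{proof}[Proof of Theorem \ref{thm:vanish}]
We construct an odd potential $\Theta$ on a suitable double such that $D+\Theta$
is injective. Lemma \ref{lem:index} then gives $\deg s=0$.

\emph{Choice of constants.} Choose $Z_1=\{|s|\le A_0\}$ so large that
\eqref{eq:growth} and $\frac\theta2|s|^2>n+|\lambda|$ hold outside $Z_1$. By
\eqref{eq:hyp} and compactness there is $0<\eps\le\theta^2/2$ such that Lemma
\ref{lem:compress} applies to
\[
 \rho=\lambda+|s|^2-\sum_j|da_j|-\eps(n+|a|^2).
\]
This determines $K$, and hence the constant $M$ of Theorem \ref{thm:steep}. Choose
$A>A_0$ with
\begin{equation}\label{eq:Alarge}
 \tfrac12\theta^2t^2>|\lambda|+n(1+6Mt+M^2)\qquad\text{for all }t\ge A .
\end{equation}
Put $A_*=4A(1+\theta)/\theta$. Let $Y$ be the double of a domain $Z_0$ which
contains $\{|s|\le A_*\}$ in its interior. Extend $w$ and the $a_j$ smoothly from
$Z_0$ to $Y$, keeping $w$ positive.

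By \eqref{eq:gs} we have $-\Delta\ge-\Delta w/w$ on $Y$. Apply Theorem
\ref{thm:steep} successively to $a_1,\dots,a_n$. We obtain functions $u_j$ with
$|u_j|\le M$ and $-\Delta\ge V$, where
\[
 V=-\frac{\Delta w}{w}+\sum_j\big(a_j^2-(a_j+u_j)^2+\mu_j\big)-\eps(n+|a|^2),
 \qquad \mu_j=\max\{|du_j|,K\}.
\]

\emph{The potential.} Let $\chi$ be a function of $|s|$ with values in $[0,1]$
and slope at most $2/A$ in absolute value, equal to $1$ for $|s|\le A$ and to $0$
for $|s|\ge2A$. By \eqref{eq:growth} we have $|d\chi|\le4|s|$.

For each $\ell>A_*$ there is a smooth function $h$ with $h(t)=t$ for $t\le2A$,
with $h(t)=\ell$ for $t\ge A_*$, and with
\[
 h(t)\ge t,\qquad 0\le h'(t)\le(1+\theta)\,h(t)^2/t^2
 \qquad\text{for }0<t\le A_* .
\]
Indeed, $1/h$ is obtained by rounding the two corners of
$\max\{\min\{\frac1t,\frac{1+\theta}t-\frac{\theta}{3A}\},\frac1\ell\}$. Define
\[
 \Theta=\begin{cases}
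 \gamma(s)+\chi\sum_ju_j\gamma_j&\text{on }\{|s|\le2A\},\\
 h(|s|)\,\gamma(s/|s|)&\text{on }\{2A\le|s|\le A_*\},\\
 \ell\,\epsilon_S\otimes\widehat\gamma&\text{on the rest of }Y.
 \end{cases}
\]
The Schr\"odinger--Lichnerowicz formula, Kato's inequality
$|\nabla\psi|\ge|d|\psi||$ and $-\Delta\ge V$ give
\[
 \|(D+\Theta)\psi\|^2\ge\int_Y\ip{\cW\psi,\psi},\qquad
 \cW=V+\frac{\scal}4+\cR+\Theta^2+\sum_ic(e_i)\nabla_{e_i}\Theta .
\]

\emph{Positivity of $\cW$.} On $\{|s|\le A\}$ we have
$\Theta^2=\sum_j(a_j+u_j)^2+|\eta|^2$, and so
\[
 \cW\ge\rho+\cQ+\sum_j\big(\mu_j+c(\nabla u_j)\gamma_j\big).
\]
On $Z_1$ this is positive by the choice of $K$. Outside $Z_1$ it is at least
$\lambda-n+(\theta-\eps)|s|^2$, which is positive.

On $\{A\le|s|\le2A\}$ we use
$(a_j+\chi u_j)^2-(a_j+u_j)^2\ge-2M|s|-M^2$ and
$|d(\chi u_j)|\le\mu_j+4M|s|$. Together with \eqref{eq:growth} they give
\[
 \cW\ge\lambda+(\theta-\eps)|s|^2-n(1+6M|s|+M^2),
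\]
which is positive by \eqref{eq:Alarge}.

On $\{2A\le|s|\le A_*\}$ the differential of $\xi\mapsto h(|\xi|)\xi/|\xi|$ at
$s$ has norm at most $(1+\theta)h^2/|s|^2$. By \eqref{eq:growth}, the last three
terms of $\cW$ add up to at least $h^2-(1+\theta)(1-\theta)h^2\ge\theta^2|s|^2$.
Hence
\[
 \cW\ge\lambda+(\theta^2-\eps)|s|^2-n(1+2M|s|+M^2)>0 .
\]

On the rest of $Y$ we have $\cW\ge\ell^2-C\ell-C$ with $C$ independent of $\ell$.
This is positive for large $\ell$, and then $D+\Theta$ is injective.
\end{proof}

\section{The codimension $k$ obstruction to small curvature}

To apply Theorem \ref{thm:vanish} we need a lower bound of order $-k^2$ for
$\cR_\Pi$. Estimating term by term gives only the order $-k^3$. We first prove the
algebraic inequality which closes this gap.

\subsection{An estimate for Clifford modules}

Let $\Pi$ and $W$ be Euclidean spaces of dimensions $k$ and $2k$. Suppose that
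they act on a finite-dimensional Hermitian space $\mathcal H$ by anticommuting
Clifford multiplications $c$ and $\gamma$, with the conventions of Section
\ref{sec:data}. For $L\in\Hom(\Pi,W)$ put
\[
 B_L=\sum_{i=1}^kc(e_i)\gamma(Le_i).
\]
On linear maps, $\ip{\cdot,\cdot}$ and $|\cdot|$ denote the Hilbert--Schmidt
product and norm.

We compare a top eigenvector with a family of special spinors. These are close to
the Gaussian states of mathematical physics, which are used to approximate
quartic fermionic Hamiltonians in \cite{BGKT,Pa}, by other methods.

\begin{lemma}\label{lem:max}
Let $J,L_0,L_1,\dots,L_m\in\Hom(\Pi,W)$. There is a linear isometric embedding
$O\colon\Pi\to W$ such that
\[
 B_{L_0}+\frac14\sum_{l\ge1}B_{L_l}^2\ \le\
 g(L_0)+\frac14\sum_{l\ge1}\big(g(L_l)^2+\dot g(L_l)\big).
\]
Here, with $T=J-OJ^*O$ and $\tilde L=LO^*J+JO^*L$,
\[
 g(L)=\ip{L,O+2T},\qquad \dot g(L)=2\ip{L-2\tilde L,\,L-OL^*O}.
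\]
\end{lemma}

\begin{proof}
Call $(O,\zeta)$ an \emph{aligned pair} if $O$ is an isometric embedding,
$0\ne\zeta\in\mathcal H$, and $(c(e)+\gamma(Oe))\zeta=0$ for all $e\in\Pi$. For
fixed $O$ the operators $c(e_i)\gamma(Oe_i)$ are commuting involutions. Each joint
eigenvector is aligned with an embedding obtained by changing the signs of some
$Oe_i$. So aligned vectors span $\mathcal H$.

Let $(O,\zeta)$ be aligned and $L\in\Hom(\Pi,W)$. The vector field
$\dot O=2(L-OL^*O)$ is tangent to the compact manifold of isometric embeddings.
Let $O_t$ be its flow line through $O$, and put $\zeta_t=e^{tB_L}\zeta$. We have
$[B_L,c(e)]=2\gamma(Le)$ and $[B_L,\gamma(\xi)]=2c(L^*\xi)$. Hence
$\Xi_t(e)=(c(e)+\gamma(O_te))\zeta_t$ solves the linear equation
\[
 \dot\Xi_t(e)=B_L\Xi_t(e)-2\,\Xi_t(L^*O_te).
\]
Thus $\Xi_t=0$, and all pairs $(O_t,\zeta_t)$ are aligned.

An aligned pair satisfies
$\ip{c(e)\gamma(\xi)\zeta,\zeta}=\re\ip{\gamma(\xi)\zeta,\gamma(Oe)\zeta}
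=\ip{\xi,Oe}|\zeta|^2$. Consequently $\frac{d}{dt}\log|\zeta_t|=\ip{L,O_t}$. Put
$\Phi(O,\zeta)=|\zeta|\,e^{\ip{J,O}}$. Along the flow we get
\[
 \tfrac{d}{dt}\log\Phi=\ip{L,O}+\ip{J,\dot O}=g(L),\qquad
 \tfrac{d^2}{dt^2}\log\Phi=\ip{L-2\tilde L,\dot O}=\dot g(L).
\]

Let $\psi$ be an eigenvector for the largest eigenvalue $\tau$ of the operator in
question. By compactness, some aligned pair maximizes $\re\ip{\psi,\zeta}/\Phi$.
The maximum is positive, so after scaling we may assume that
$\re\ip{\psi,\zeta}=\Phi(O,\zeta)=1$ for this pair. Then
$\re\ip{\psi,\zeta_t}\le\Phi(O_t,\zeta_t)$, with equality at $t=0$. Differentiating,
we obtain for every $L$
\[
 \re\ip{\psi,B_L\zeta}=g(L),\qquad
 \re\ip{\psi,B_L^2\zeta}\le g(L)^2+\dot g(L).
\]
Since $\tau=\re\ip{\psi,(B_{L_0}+\frac14\sum_lB_{L_l}^2)\zeta}$, the claim follows.
\end{proof}

The choice $J=0$ already gives the correct order in $k$. A non-zero $J$ is needed
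only to reach the conjectured constant.

\begin{proposition}\label{prop:alg}
Let $k\ge4$, let $P\in\Hom(\Pi,W)$ have operator norm at most $1$, and let $t$ be
the mean of its $k$ singular values. Put $H=1-P^*P$ and assume that
\begin{equation}\label{eq:bilin}
 \sum_{l=1}^m\ip{L_le,\xi}^2\le\ip{He,e}\,|\xi|^2\qquad(e\in\Pi,\ \xi\in W).
\end{equation}
If $0\le\sigma\le\frac1{12}$ and $h\ge12\sigma k$, then
\[
 hB_P+\frac14\sum_l\big(B_{L_l}^2-|L_l|^2\big)\le
 kht+\frac k4(1-t^2)\Big(k(5+16\sigma^2-20\sigma t)-4(1-2\sigma)^2\Big).
\]
\end{proposition}

\begin{proof}
We use two consequences of \eqref{eq:bilin}:
\begin{equation}\label{eq:two}
 \sum_l\ip{L_l,L}^2\le|L|^2\tr H,\qquad
 \sum_l\ip{AL_lA',L_l}\le\tr A\cdot\tr(HA').
\end{equation}
The first holds for every $L$, by the triangle and Cauchy--Schwarz inequalities.
The second holds for symmetric $A,A'\ge0$, by expansion in eigenvectors. It
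remains true if one of $A,A'$ is symmetric and non-negative and the other has
non-negative symmetric part.

Apply Lemma \ref{lem:max} with $L_0=hP$ and $J=\sigma P$. Put $Q=OO^*$ and
$C=O^*J$, and let $\sym L$ be the symmetric part of $O^*L$. From
$L^*O=2\sym L-O^*L$ we get
\[
 \dot g(L)=2\ip{L-2\tilde L,(1+Q)L}-4|\sym(L-\tilde L)|^2+4|\sym\tilde L|^2 .
\]
Accordingly we split $g(L)^2+\dot g(L)-|L|^2$ into three parts.

\emph{First part.} We have
\[
 2\ip{L-2\tilde L,(1+Q)L}-|L|^2=4\ip{(1+Q)L(\sigma-C),L}+\ip{AL,L},
\]
where $A=1+2Q-4\sigma(1+Q)-4(1+Q)JO^*$. The symmetric part of $\sigma-C$ is
non-negative. So is that of $A$, because with $x=|Q\xi|$ and $y=|\xi-Q\xi|$
\[
 \ip{A\xi,\xi}\ge(3-16\sigma)x^2-4\sigma xy+(1-4\sigma)y^2\ge0 .
\]
Moreover $\tr(1+Q)=3k$ and $\tr A=4k-12\sigma k-8\tr C$. By \eqref{eq:two}, the
sum of the first parts over $l$ is at most
\begin{equation}\label{eq:p1}
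 (4k-8\tr C)\tr H-12k\tr(HC).
\end{equation}

\emph{Second part.} We have $O^*\tilde L=O^*LC+CO^*L$, and $C$ has operator norm
at most $\sigma$. So \eqref{eq:two} gives
\begin{equation}\label{eq:p2}
 4\sum_l|\sym\tilde L_l|^2\le8\sum_l\big(|O^*L_lC|^2+|CO^*L_l|^2\big)
 \le16k\sigma^2\tr H .
\end{equation}

\emph{Third part.} The map $O^*T$ is skew, so $|O+2T|^2=k+4|T|^2$. Put
$G_0=((k+4|T|^2)\tr H)^{1/2}$. By \eqref{eq:two}, the vector $(g(L_l))_l$ has
length $G\le G_0$, and the vector $(2\ip{L_l,J})_l$ has length at most
$2\sigma G_0$. The trace of $\sym(L-\tilde L)$ is $g(L)-2\ip{L,J}$. Therefore
\[
 \sum_l\big(g(L_l)^2-4|\sym(L_l-\tilde L_l)|^2\big)
 \le G^2-\frac4k\,(G-2\sigma G_0)_+^2 .
\]
For $k\ge4$ the right hand side is non-decreasing in $G$. Taking $G=G_0$, we see
that it is at most
\begin{equation}\label{eq:p3}
 \big(k+4|T|^2-4(1-2\sigma)^2\big)\tr H .
\end{equation}

It remains to remove the dependence on $O$. Let $(e_i)$ be an orthonormal
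eigenbasis of $P_0=(P^*P)^{1/2}$, with eigenvalues $t_i\in[0,1]$. Put
$\delta_i=t_i-\ip{Pe_i,Oe_i}\ge0$ and $P_1=P-OP_0$. Then
$|P_1|^2=2\sum t_i\delta_i$ and $T=\sigma(P_1-OP_1^*O)$, so
$|T|\le2\sigma|P_1|$. Also $\ip{P,T}=\ip{P_1,T}$, since $O^*T$ is skew. Hence
\begin{gather*}
 |T|^2\le8\sigma^2\sum_it_i\delta_i,\qquad
 g(hP)\le h\sum_i\big(t_i-(1-8\sigma t_i)\delta_i\big),\\
 \tr C=\sigma\sum_i(t_i-\delta_i),\qquad
 \tr(HC)=\sigma\sum_i(1-t_i^2)(t_i-\delta_i).
\end{gather*}
Now add $g(hP)$ to a quarter of the sum of \eqref{eq:p1}, \eqref{eq:p2} and
\eqref{eq:p3}. Since $\tr H\le k$ and $h\ge12\sigma k$, the coefficient of
$\delta_i$ is at most
\[
 k\sigma\big(8\sigma t_i+2+3(1-t_i^2)-12(1-8\sigma t_i)\big)
 \le k\sigma\big(-7+\tfrac{26}3t_i-3t_i^2\big)\le0 .
\]
So we may drop the $\delta_i$. What is left is
\[
 kht+\frac14\sum_i(1-t_i^2)(\alpha-12k\sigma t_i),\qquad
 \alpha=k(5+16\sigma^2-8\sigma t)-4(1-2\sigma)^2 .
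\]
As $\alpha\ge3k$, the function $x\mapsto(1-x^2)(\alpha-12k\sigma x)$ is concave on
$[0,1]$. Jensen's inequality finishes the proof.
\end{proof}

\subsection{The normal tube}

Let $f\colon\overline X\to\R^{N}$ be an immersion of an oriented $n$-manifold,
not necessarily compact or complete. Assume that $N=n+k$ is even and that
$|\II(\tau,\tau)|\le\kappa|\tau|^2$ for a constant $\kappa<1$. The shape operators
$A_\xi$ are symmetric, so they have norm at most $\kappa|\xi|$.

Let $p\colon Z\to\overline X$ be the open unit disc bundle of the normal bundle.
Let $\nu$ be the pullback of the normal bundle, with its connection, and let $v$
be the tautological section of $\nu$. Put
\[
 r=|v|,\qquad z=\frac1{1-r},\qquad y=z-1=rz .
\]
The differential of $(x,v)\mapsto f(x)+v$ is the identity on vertical vectors,
and it sends the horizontal lift of $\tau$ to $(1-A_v)\tau$. So this map is a
local diffeomorphism, and it makes $Z$ a flat spin manifold. Horizontal and
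vertical vectors are orthogonal. If $P\colon TZ\to\nu$ denotes the vertical
projection, then
\begin{equation}\label{eq:tube}
 \nabla v=P,\qquad |dp(e)|^2\le\frac{|e|^2-|Pe|^2}{(1-\kappa r)^2}
 \le z^2\big(|e|^2-|Pe|^2\big).
\end{equation}

Let $(\tau_l)$ be an orthonormal basis of $T_x\overline X$, and put
$\II_l(e)=\II(dp(e),\tau_l)$. The Ricci equation says that
$R^\nu(e,e')=\sum_l\II_l(e)\wedge\II_l(e')$. In particular, $dp$ and $\cR$ are
bounded on $Z$.

For a $k$-plane $\Pi$, let $L_1,\dots,L_{2n}\colon\Pi\to W=\nu\oplus\nu$ be the
maps $(\II_l,0)$ and $(0,\II_l)$. By \eqref{eq:der},
\begin{equation}\label{eq:sos}
 \cR_\Pi=\frac14\sum_l\sum_{i\ne j}c(e_i)c(e_j)\gamma(L_le_i)\gamma(L_le_j)
 =-\frac14\sum_l\big(B_{L_l}^2-|L_l|^2\big).
\end{equation}
For $\xi=(\xi_1,\xi_2)\in W$ we get from \eqref{eq:tube}
\begin{equation}\label{eq:Lbound}
 \sum_l\ip{L_le,\xi}^2=|A_{\xi_1}dp(e)|^2+|A_{\xi_2}dp(e)|^2
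 \le z^2\big(|e|^2-|Pe|^2\big)|\xi|^2 .
\end{equation}

\begin{proposition}\label{prop:point}
Let $b=k+1$ for $k=2,3$, and $b=2k$ for $k\ge4$. Then the $C^1$-section
$\eta=bz\,v$ satisfies $|\eta|^2+\cQ_\Pi\ge-\Lambda_k$ for every $k$-plane $\Pi$.
\end{proposition}

\begin{proof}
By continuity we may assume $r>0$. We have $|\eta|=by$ and
\begin{equation}\label{eq:deta}
 \nabla_e\eta=bz\,Pe+bzy\,dr(e)\,\frac vr .
\end{equation}

\emph{The cases $k=2,3$.} Choose an orthonormal basis of $\Pi$ with $dr(e_i)=0$
for $i\ge2$, and put $t_i=|Pe_i|$. Then $|\nabla_{e_1}\eta|\le bz^2t_1$, and
$|\nabla_{e_i}\eta|=bzt_i$ for $i\ge2$. By \eqref{eq:Lbound}, the operator norm of
$R^\nu(e_i,e_j)$ is at most $2z^2(1-t_i^2)^{1/2}(1-t_j^2)^{1/2}$. This
endomorphism has rank at most two, so $R^E(e_i,e_j)$ has the same norm. Hence
$\cR_\Pi\ge-(k-1)z^2\sum_i(1-t_i^2)$.

Maximizing over each $t_i\in[0,1]$ and using $b\ge2(k-1)$, we obtain
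\[
 -|\eta|^2-\cQ_\Pi\le\big(b+(k-1)^2\big)(1+y)^2+\frac{b^2}4-b^2y^2 .
\]
The maximum over $y$ is $9.45<\Lambda_2$ for $k=2$, and $20<\Lambda_3$ for $k=3$.

\emph{The case $k\ge4$.} Put $\eps=1/k\le\frac14$. By \eqref{eq:Lbound},
Proposition \ref{prop:alg} applies to the maps $L_l/z$ and $-P|_\Pi$, with
$h=2k/z$. The second summand in \eqref{eq:deta} contributes an operator of norm
at most $2kzy$ to $\cQ_\Pi$. With \eqref{eq:sos} we find
\[
 -|\eta|^2-\cQ_\Pi\le k^2\,\Gamma,\qquad
 \Gamma=2tz+\beta z^2+2\eps zy-4y^2,
\]
where $t\in[0,1]$ and
$\beta=\frac14(1-t^2)\big(5+16\sigma^2-20\sigma t-4\eps(1-2\sigma)^2\big)$. We
have to show that $\Gamma\le2.45$ for some admissible $\sigma$.

If $z\ge2$, take $\sigma=0$. Since $\frac54-\eps\ge1$, we have
$2tz+\beta z^2\le1+(\frac54-\eps)z^2$. Using $2zy-z^2=y^2-1\ge0$, we get
\[
 \Gamma\le1+\tfrac54(1+y)^2+\tfrac14(y^2-1)-4y^2=2+\tfrac52y(1-y)\le2 .
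\]

If $z\le2$, then $h\ge k$ and we may take $\sigma=\frac1{12}$. This gives
$\beta=\frac1{36}(1-t^2)(46-15t-25\eps)$. Now
\[
 2.45-\Gamma=(2.45-2t-\beta)-2(t+\beta+\eps)\,y+(4-\beta-2\eps)\,y^2
\]
has positive leading coefficient. Its discriminant is non-positive if and only if
\begin{equation}\label{eq:num}
 6.45\,\beta\le(2.45-2t)(4-2\eps)-(t+\eps)^2 .
\end{equation}
The left hand side is affine in $\eps$ and the right hand side is concave. So it
suffices to treat $\eps=0$ and $\eps=\frac14$. Note that $6.45/36<0.18$.

For $\eps=0$ the right hand side is $9.8-8t-t^2\ge(1-t)(9+3t)$, and
\[
 9+3t-0.18(1+t)(46-15t)=2.7t^2-2.58t+0.72>0 .
\]
For $\eps=\frac14$ it is $8.5125-7.5t-t^2\ge(1-t)(8.5+t)$, and
\[
 8.5+t-0.18(1+t)(39.75-15t)=2.7t^2-3.455t+1.345>0 .
\]
In both cases positivity holds because the discriminant is negative. This proves
\eqref{eq:num}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
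Suppose that the eigenvalue exceeds $\Lambda_k$. After a dilation by a factor
slightly larger than $1$ we have $\kappa(f)<1$, and the open $1$-neighborhood of
$f(X)$ lies in a bounded connected open set whose first Dirichlet eigenvalue
$\lambda$ still exceeds $\Lambda_k$. Let $w>0$ be a corresponding eigenfunction.

Give $X$ the induced metric. Choose an oriented covering with a map of non-zero
degree and very small Lipschitz constant to $S^n$, equal to the north pole outside
a compact set. Let $\overline X$ be the complement of the preimage of the north
pole. Composing with stereographic projection and a small translation, we get a
proper map $a\colon\overline X\to\R^n$ of non-zero degree which has $0$ as a
regular value. For any prescribed $\delta>0$ we can arrange that
\begin{equation}\label{eq:da}
 \sum_j|da_j|\le\delta\,(1+|a|^2).
\end{equation}
If $n+k$ is odd, we replace $\overline X$ by $\overline X\times(-R,R)$, immersed
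in $\R^{n+k+1}$. We add the component $a_{n+1}(x)=\tan(\pi x/2R)$ with $R$ large,
and we let $w$ be independent of the new variable. This changes neither $k$ nor
$\kappa$ nor $\lambda$. So we may assume that $n+k$ is even.

Form the tube $Z$, and pull back $w$ and $a$. Then $-\Delta w=\lambda w$ and
$\scal=0$ on $Z$. Since $|dp|\le(1-\kappa)^{-1}$, we may assume \eqref{eq:da} on
$Z$, with $\delta$ as small as we wish.

For $k\ge2$ take the section $\eta$ of Proposition \ref{prop:point}. We make it
smooth by changing the factor $z$ near $r=0$ to a positive function of $r$ which
is constant close to $0$. This changes $\eta$ arbitrarily little in $C^1$. By
\eqref{eq:deta} and $b\ge3$ we have $|\nabla\eta|_1\le\frac12|\eta|^2+C$.

For $k=1$ the bundle $\nu$ is flat. We take $\eta=b\tan(\pi r/2)\,v/r$ with $b$
slightly larger than $\pi/2$. Then
$|\nabla\eta|_1=\frac{\pi b}2+\frac{\pi}{2b}|\eta|^2$.

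In all cases there are constants $\Lambda<\lambda$, $\vartheta<1$ and $C$,
independent of $\delta$, such that
\[
 |\eta|^2+\cQ_\Pi\ge-\Lambda,\qquad
 |\nabla\eta|_1+\|\cR\|\le\vartheta|\eta|^2+C .
\]
Let $\delta<\min\{1,\lambda-\Lambda\}$. Then $s=(a,\eta)$ has proper norm and
satisfies \eqref{eq:growth} and \eqref{eq:hyp}. Its zeros are the zeros of $a$ on
the zero section of $Z$. They are transverse, and $\deg s=\pm\deg a\ne0$. This
contradicts Theorem \ref{thm:vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\kappa=\kappa(f)$. The immersion $\kappa f$ has normal curvature $1$, and the
$1$-neighborhood of its image lies in a ball of radius $\kappa+1$. The first
Dirichlet eigenvalue of this ball is $j^2/(\kappa+1)^2$. By domain monotonicity
and Theorem \ref{thm:eigen},
\[
 \frac{j^2}{(\kappa+1)^2}\le\Lambda_k\le\frac{\pi^2k^2}4 .
\]
This is the first inequality. The second follows from $j\ge N/2$, which holds
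because $N\|\phi\|^2=-2\int\phi\,\ip{x,\nabla\phi}\le2\|\phi\|\,\|d\phi\|$ for
all $\phi$ supported in the unit ball.
\end{proof}

\begin{remark}
The following related questions are not answered here.
\begin{itemize}
\item One may ask for a bound of order $n/k$ for all closed manifolds without
metrics of positive scalar curvature, compare \cite{GrF}. Our argument needs the
$n$ potentials provided by enlargeability. Does the bound hold for spin manifolds
with non-zero Rosenberg index, for example for Hitchin's exotic spheres?
\item Gromov's toric hypersurfaces in the unit ball have curvature of order
$n^{3/2}$, and he expects the optimal growth to be faster than linear \cite{GrM}.
Theorem \ref{thm:main} does not decide this.
\end{itemize}
\end{remark}

\begin{thebibliography}{BGKT}

\bibitem[BZ]{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions
via singular dimension descent}, arXiv:2606.20528.

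\bibitem[BGKT]{BGKT} S.~Bravyi, D.~Gosset, R.~K\"onig and K.~Temme,
\emph{Approximation algorithms for quantum many-body problems},
J. Math. Phys. \textbf{60} (2019); arXiv:1808.01734.

\bibitem[Ce]{Ce} S.~Cecchini, \emph{A long neck principle for Riemannian spin
manifolds with positive scalar curvature}, Geom. Funct. Anal. \textbf{30} (2020),
1183--1223.

\bibitem[Gr1]{GrM} M.~Gromov, \emph{Metric inequalities with scalar curvature},
Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem[Gr2]{GrF} M.~Gromov, \emph{Four lectures on scalar curvature},
arXiv:1908.10612.

\bibitem[Gr3]{GrS} M.~Gromov, \emph{Scalar curvature, injectivity radius and
immersions with small second fundamental forms}, arXiv:2203.14013.

\bibitem[Gr4]{GrK} M.~Gromov, \emph{Curvature, Kolmogorov diameter, Hilbert
rational designs and overtwisted immersions}, arXiv:2210.13256.

\bibitem[GL]{GL} M.~Gromov and H.~B. Lawson, \emph{Positive scalar curvature and
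the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES
\textbf{58} (1983), 83--196.

\bibitem[HPS]{HPS} B.~Hanke, D.~Pape and T.~Schick, \emph{Codimension two index
obstructions to positive scalar curvature}, Ann. Inst. Fourier \textbf{65}
(2015), 2681--2710.

\bibitem[LM]{LM} H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry},
Princeton University Press, 1989.

\bibitem[OA]{OA} OpenAI, \emph{Positive scalar curvature and uniform
codimension-two width}, preprint, 2026, github.com/openai/math.

\bibitem[Pa]{Pa} O.~Parekh, \emph{Improved classical optimization of fermionic
Hamiltonians beyond Gaussian states}, arXiv:2610.12844.

\bibitem[Pe]{Pe} A.~Petrunin, \emph{Gromov's tori are optimal},
Geom. Funct. Anal. \textbf{34} (2024); arXiv:2304.00886.

\bibitem[SY]{SY} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with
positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

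\bibitem[SZ]{SZ} P.~Sternberg and K.~Zumbrun, \emph{Connectivity of phase
boundaries in strictly convex domains}, Arch. Rational Mech. Anal. \textbf{141}
(1998), 375--400.

\bibitem[To]{To} Y.~Tonegawa, \emph{On stable critical points for a singular
perturbation problem}, Comm. Anal. Geom. \textbf{13} (2005), 439--459.

\bibitem[WXY]{WXY} J.~Wang, Z.~Xie and G.~Yu, \emph{A proof of Gromov's cube
inequality on scalar curvature}, J. Differential Geom. \textbf{128} (2024).

\bibitem[Ze]{Ze} R.~Zeidler, \emph{Band width estimates via the Dirac operator},
J. Differential Geom. \textbf{122} (2022), 155--183.

\end{thebibliography}
\end{document}
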